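\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{Equidistribution of Hecke orbits on Siegel modular varieties modulo $p$}
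\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the prime-to-$p$ Hecke translates of an ordinary principally polarized abelian variety of dimension $g\ge 2$ over $\overline{\F}_p$ are equidistributed for the Zariski topology. For isogenies whose level is a high power of a prime or has enough large prime factors, we give a power saving estimate which is uniform in the abelian variety and in $p$. This makes Chai's density theorem effective. It follows that congruences of Siegel modular forms of weight $k$ can be tested on the images of one ordinary abelian variety under isogenies of degree polynomial in $k$, and that $p$-adic Hecke orbits with ordinary reduction converge to the Gauss point.
\end{abstract}

\section{Introduction}
Chai \cite{chai1995} proved that the Hecke orbit of an ordinary point is Zariski dense in the moduli space of principally polarized abelian varieties in characteristic $p$. In terms of modular forms, this means that a nonzero Siegel modular form $f$ modulo $p$ cannot vanish at all abelian varieties isogenous to a given ordinary one. The theorem leaves two questions. The first is how large the degree of an isogeny must be, in terms of the weight of $f$, in order to reach a point where $f$ does not vanish. The second is whether the orbit is \textit{equidistributed}, that is, whether the proportion of the isogenies of level $N$ which lead to a zero of $f$ tends to $0$ as $N$ grows.

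Over $\C$, the equidistribution of Hecke orbits is known by Clozel-Oh-Ullmo \cite{cou} and Eskin-Oh \cite{eo}. For modular curves, Herrero-Menares-Rivera-Letelier \cite{hmr} showed that $p$-adic Hecke orbits with ordinary reduction converge to the Gauss point. In characteristic $p$ and in higher dimension, Chai's theorem is the ordinary case of the Hecke orbit conjecture of Chai and Oort (see \cite{chai2005}). It was extended to other Shimura varieties by Maulik-Shankar-Tang \cite{mst} and van Hoften \cite{vh}, and D'Addezio-van Hoften \cite{dvh} treated non-ordinary points. These theorems determine the Zariski closure of an orbit. As far as we know, neither a polynomial bound nor the equidistribution has been obtained in degree $g\ge 2$.

In this paper, we answer both questions for every $g\ge 2$. Our bound for the first question is polynomial in the weight, and it depends neither on $p$ nor on the ordinary point. It is an analogue of the Sturm bounds \cite{sturm}, \cite{rr}, in which values at isogenous abelian varieties replace Fourier coefficients. For the proof, we let the Hecke operators act on square summable functions on the set of all subvarieties, each weighted by its degree. The spectral gap on this space, combined with B\'ezout's inequality, allows an induction on the codimension.

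\section{Statement of the results}
We fix an integer $g\ge 2$ and put
\[
  n=\frac{g(g+1)}{2},\qquad \sigma=\frac{n(n+1)}{2}+1 .
\]
Let $\omega$ be the determinant of the Hodge bundle on the moduli stack of principally polarized abelian varieties of dimension $g$. For a ring $R$, we denote by $M_k(R)$ the module of global sections of $\omega^k$ over $R$. Its elements are the Siegel modular forms of degree $g$ and weight $k$ over $R$. We always assume $k\ge 1$.

Let $K$ be an algebraically closed field of characteristic $p>0$ and $\cA$ the coarse moduli space over $K$. It is irreducible of dimension $n$. For $x=(A,\lambda)\in\cA(K)$ and a positive integer $N$ prime to $p$, we put
\[
  \cL_N(x)=\left\{H\subset A[N]\bigm| H\simeq(\Z/N\Z)^g,\ H\text{ is isotropic for the Weil pairing}\right\}.
\]
The number of its elements is
\[
  D(N)=N^{n}\prod_{\ell\mid N}\prod_{i=1}^{g}(1+\ell^{-i}).
\]
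Here and below, $\ell$ denotes a prime number different from $p$. For $H\in\cL_N(x)$, the quotient $A/H$ has a unique principal polarization whose pullback is $N\lambda$. We denote the resulting point by $x/H$. The \textit{$\ell$-adic Hecke orbit} of $x$ is the set of the points obtained from $x$ by repeating this operation with $N=\ell$. For $f\in M_k(K)$, we put
\[
  z_N(f,x)=\frac{\#\{H\in\cL_N(x)\mid f(x/H)=0\}}{D(N)} .
\]
Our first result is the following.

\begin{Thm}
\label{thm:1}
There exists a constant $C$, depending only on $g$, with the following property. Let $x\in\cA(K)$ be ordinary, $f\in M_k(K)$ nonzero and $N$ prime to $p$.
\begin{enumerate}
\item If $\ell^r$ is the exact power of a prime $\ell$ dividing $N$, then
\begin{equation}
\label{eq:main}
  z_N(f,x)\le C\,k\,(r+1)^{g}\,\ell^{-g[r/\sigma]},
\end{equation}
where $[\cdot]$ denotes the integer part.
\item If $N$ has $n$ distinct prime divisors which are at least $Q\ge 2$, then
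\[
  z_N(f,x)\le C\,k\,Q^{-g/n}.
\]
\end{enumerate}
\end{Thm}

For a fixed point, we need no condition on the factorization of $N$.

\begin{Thm}
\label{thm:2}
Let $K=\overline{\F}_p$. Let $x\in\cA(K)$ be ordinary and $f\in M_k(K)$ nonzero. Then $z_N(f,x)\to 0$ as $N\to\infty$ through the integers prime to $p$.
\end{Thm}

For a point which is not necessarily ordinary, we have the same estimate relative to the closure of its orbit.

\begin{Thm}
\label{thm:3}
Let $x\in\cA(K)$ and $f\in M_k(K)$. Assume that $f$ does not vanish identically on any irreducible component of the Zariski closure of the $\ell$-adic Hecke orbit of $x$. Then \eqref{eq:main} holds for $N=\ell^r$ and all $r\ge 0$.
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item Fix $\ell$ and $\varepsilon>0$. The right hand side of \eqref{eq:main} is less than $1$ as soon as $\ell^r\ge C(g,\ell,\varepsilon)\,k^{\sigma/g+\varepsilon}$. For $g=2$, we have $\sigma/g=7/2$.
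\item If $N$ runs through prime numbers, Theorem \ref{thm:1} gives no information. In this case we have only Theorem \ref{thm:2}, whose proof gives no rate and no uniformity in $x$.
\item Theorems \ref{thm:1} and \ref{thm:2} use Chai's theorem and do not reprove it.
\item The spectral bound which we use is due to Oh \cite{oh}. It was applied to complex Hecke orbits in \cite{cou}, and property (T) was applied to the finite graphs of superspecial points in \cite{aty}. Our induction on the codimension follows the pattern of the zero estimates in transcendence theory \cite{philippon} and of the escape from subvarieties in \cite{emo}.
\end{enumerate}
\end{Rem}

Let $\cO$ be the ring of integers of $\C_p$. For $f\in M_k(\C_p)$, let $\|f\|$ be the maximum of the absolute values of its Fourier coefficients. For a principally polarized abelian scheme $y$ over $\cO$, we define $|f(y)|$ by using a generator of $\omega$ at $y$.

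\begin{Cor}
\label{cor:1}
Let $x$ be a principally polarized abelian scheme of dimension $g$ over $\cO$ with ordinary reduction.
\begin{enumerate}
\item If the right hand side of \eqref{eq:main} is less than $1$, then
\[
  \|f\|=\max_{H\in\cL_{\ell^r}(x)}|f(x/H)|\qquad\text{for all }f\in M_k(\C_p).
\]
In particular, for $\nu\ge 1$, two forms in $M_k(\cO)$ are congruent modulo $p^{\nu}$ if and only if their values at these points are congruent modulo $p^{\nu}$.
\item As $N\to\infty$ through the integers prime to $p$, the measures
\[
  \frac{1}{D(N)}\sum_{H\in\cL_N(x)}\delta_{x/H}
\]
on the Berkovich space of the minimal compactification over $\C_p$ converge weakly to the Dirac measure at the Gauss point, that is, the point defined by $\|\cdot\|$.
\end{enumerate}
\end{Cor}

We do not claim that the exponent $\sigma/g$ is the best one. However, the polynomial growth in $k$ is necessary.

\begin{Thm}
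\label{thm:4}
There exists a constant $C'$, depending only on $g$, such that for any $x\in\cA(K)$ and $N=\ell^r$ there is a nonzero form $f$ of weight at most $C'N$ with $z_N(f,x)=1$.
\end{Thm}

\section{Notation}
\label{sec:3}
By a \textit{subvariety} we mean an irreducible closed subset. We identify it with its generic point. We denote by $\cP$ the set of all subvarieties of $\cA$, including the points and $\cA$ itself.

For $M\ge 3$ prime to $p$, let $X_M$ be the moduli scheme over $K$ of principally polarized abelian varieties $A$ with a symplectic similitude $(\Z/M\Z)^{2g}\simeq A[M]$. We use the following facts from \cite[Chapters IV and V]{fc}. The scheme $X_M$ is smooth of pure dimension $n$, and $\cA$ is its quotient by $\GSp_{2g}(\Z/M\Z)$. It has a normal projective compactification $X_M^*$ whose boundary has codimension $g$, and $\omega$ extends to an ample line bundle on $X_M^*$. The top self-intersection number of $\omega$ on $X_M^*$ does not depend on $K$, because it can be computed on a toroidal compactification which is smooth and proper over $\Z[1/M]$.

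By a \textit{cover} we mean a scheme $Y$ which is finite, \'etale and surjective over some $X_M$. Let $Y^*$ be the normalization of $X_M^*$ in $Y$. Since $g\ge 2$, every section of $\omega^k$ on $Y$ extends to $Y^*$. Hence
\begin{equation}
\label{eq:proj}
  Y^*=\mathrm{Proj}\bigoplus_{k\ge 0}H^0(Y,\omega^k).
\end{equation}
For a subvariety $Z$ of $Y$, let $\deg Z$ be the degree with respect to $\omega$ of its closure in $Y^*$. This is a positive integer. We denote by $\deg Y$ the sum of the degrees of the components of $Y$ and put
\[
  d(Z)=\deg Z/\deg Y .
\]
By \eqref{eq:proj}, an isomorphism of covers which preserves the isomorphism class of $\omega$ preserves $d$. If $Y'\to Y$ is finite \'etale of constant degree and $Z'$ runs over the components of the inverse image of $Z$, then the projection formula gives
\begin{equation}
\label{eq:push}
  \sum_{Z'}d(Z')=d(Z).
\end{equation}

For $W\in\cP$, we define $d(W)$ as the sum of $d(Z)$ over the components $Z$ of the inverse image of $W$ in $X_M$. By \eqref{eq:push}, it does not depend on $M$. Taking $M=3$ or $M=4$, we see that there is a constant $0<d_0\le 1$, depending only on $g$, such that
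\begin{equation}
\label{eq:d0}
  d(W)\ge d_0\qquad\text{for all }W\in\cP .
\end{equation}
For a subset $\mathcal{S}$ of $\cP$, we denote by $L^2(\mathcal{S})$ the Hilbert space of functions $\varphi$ on $\mathcal{S}$ with
\[
  \|\varphi\|_2^2=\sum_{W\in\mathcal{S}}|\varphi(W)|^2d(W)<\infty .
\]
We extend such functions by zero to $\cP$. We use the same notation for sets of subvarieties of a cover.

\section{Hecke operators on subvarieties}
In this section, we define Hecke operators on functions on $\cP$ and bound their norms.

\subsection{Definition of Hecke operators}
Let $N$ be prime to $p$ and $\cL_N$ the set of isotropic subgroups of $(\Z/N\Z)^{2g}$ isomorphic to $(\Z/N\Z)^g$. Take a multiple $M\ge 3$ of $N$ which is prime to $p$. Through the level structure, each $H\in\cL_N$ defines a finite morphism
\[
  \pi_H:X_M\longrightarrow\cA,\qquad x\longmapsto x/H .
\]
The isogeny $A\to A/H$ is \'etale, so it identifies the Hodge bundles. Therefore a form in $M_k(K)$ pulls back under $\pi_H$ to a section of $\omega^k$ on $X_M$.

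For $W\in\cP$, we choose a component $Z$ of its inverse image in $X_M$ and put $W/H=\pi_H(Z)$. Another choice of $Z$ only permutes the members of the family $(W/H)_{H\in\cL_N}$. We call them the \textit{translates of $W$ of level $N$}. For a function $\varphi$ on $\cP$, we define
\[
  (P_N\varphi)(W)=\frac{1}{D(N)}\sum_{H\in\cL_N}\varphi(W/H).
\]
For $f\in M_k(K)$, we put $\chi_f(W)=1$ if $f$ vanishes identically on $W$, and $\chi_f(W)=0$ otherwise. Then $z_N(f,x)=(P_N\chi_f)(x)$.

\begin{Lem}
\label{lem:basic}
\begin{enumerate}
\item If $W'$ is a translate of $W$ of level $N$, then $\dim W'=\dim W$, and $W$ is a translate of $W'$ of level $N$.
\item If $W_1\subset W$, we can index the translates so that $W_1/H\subset W/H$ for all $H\in\cL_N$.
\item If $N$ and $N'$ are coprime, then $P_{NN'}=P_NP_{N'}=P_{N'}P_N$.
\item If $N=N_0N_1\cdots N_n$ is a power of $\ell$ and $\varphi\ge 0$, then
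\[
  P_N\varphi\le 3^{n+1}P_{N_0}P_{N_n}\cdots P_{N_1}\varphi .
\]
\end{enumerate}
\end{Lem}
\begin{proof}
The morphism $\pi_H$ is finite, and the quotient of $A/H$ by $A[N]/H$ is $A$. This proves 1. For 2, we choose the component above $W_1$ inside the component above $W$. Assertion 3 follows from the Chinese remainder theorem.

If $N=ab$ and $H\in\cL_N(x)$, then $H[a]\in\cL_a(x)$ and $H/H[a]\in\cL_b(x/H[a])$. Repeating this, we attach to $H$ a chain of isogenies of levels $N_0,N_n,\dots,N_1$ from $x$ to $x/H$. The chain determines $H$. Since $\ell^{rn}\le D(\ell^r)\le 3\ell^{rn}$, we obtain 4.
\end{proof}

\subsection{The $\ell$-adic tower}
\label{subsec:tower}
We put $G=\GSp_{2g}(\Q_\ell)$, $G^1=\Sp_{2g}(\Q_\ell)$, $\cK=\GSp_{2g}(\Z_\ell)$ and $b=\mathrm{diag}(1_g,\ell^{-1}1_g)$. We say that an open subgroup $U$ of $\cK$ is \textit{small} if it is contained in the principal congruence subgroup of level $\ell^2$. For such $U$, let $X_U$ be the moduli scheme of triples $(A,\lambda,\eta U)$, where $\eta:\Z_\ell^{2g}\simeq T_\ell A$ is a symplectic similitude. It is a cover.

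The group $G$ acts on the projective system $(X_U)_U$ from the right (see \cite{chai1995}). Namely, $\gamma\in G$ sends $(A,\lambda,\eta)$ to $(A',\lambda',\eta\gamma)$. Here $A'$ is related to $A$ by an $\ell$-power quasi-isogeny, $T_\ell A'=\eta\gamma\Z_\ell^{2g}$, and $\lambda'$ is the principal polarization in $\ell^{\Z}\lambda$. If $U$ and $\gamma^{-1}U\gamma$ are small, this gives an isomorphism $X_U\simeq X_{\gamma^{-1}U\gamma}$. It preserves $\omega$ because $\ell\ne p$. Hence it preserves $d$.

The scalar $\ell$ acts trivially. By the Cartan decomposition, every element of $G$ is a product of a power of $\ell$ and of elements of $\cK$ and of $\cK b\cK$. Therefore the $\ell$-adic Hecke orbits defined in Section 2 are the images of the $G$-orbits, which is the usual definition.

\subsection{Periodic subvarieties}
The \textit{$\ell$-orbit} of $W\in\cP$ is the set of subvarieties obtained from $W$ by repeatedly taking translates of level $\ell$. By Lemma \ref{lem:basic}, the $\ell$-orbits form a partition of $\cP$. We say that $W$ is \textit{$\ell$-periodic} if its $\ell$-orbit is finite. We denote by $\cP_\ell$ the set of subvarieties which are not $\ell$-periodic.

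If $W$ is $\ell$-periodic, then so is every translate of $W$ of any level. Indeed, for a prime $\ell'\ne\ell,p$, the translates of level $\ell'$ of the members of the $\ell$-orbit of $W$ form a finite union of $\ell$-orbits which is a finite set, by assertion 3 of Lemma \ref{lem:basic}.

\begin{Thm}[Chai \cite{chai1995}]
\label{thm:chai}
For every prime $\ell\ne p$, the $\ell$-adic Hecke orbit of an ordinary point of $\cA(K)$ is Zariski dense in $\cA$.
\end{Thm}

\begin{Lem}
\label{lem:periodic}
Let $W$ be an $\ell$-periodic subvariety and $x\in W(K)$. Then $W$ contains an irreducible component of the closure $V$ of the $\ell$-adic Hecke orbit of $x$. In particular, if $x$ is ordinary, then $W=\cA$.
\end{Lem}
\begin{proof}
The union of the members of the $\ell$-orbit of $W$ is closed. By assertion 2 of Lemma \ref{lem:basic}, it contains the orbit of $x$, and hence $V$. Let $V_1$ be a component of $V$ of maximal dimension. It is contained in a member of the $\ell$-orbit of $W$. By assertions 1 and 2 of the same lemma, $W$ contains a member $V_2$ of the $\ell$-orbit of $V_1$. The points of the orbit of $x$ which lie in $V_1$ are dense in $V_1$. This property passes to translates of level $\ell$, so $V_2\subset V$. Since $\dim V_2=\dim V_1$, the subvariety $V_2$ is a component of $V$. The last assertion follows from Theorem \ref{thm:chai}.
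\end{proof}

\subsection{Norms of Hecke operators}
For $r\ge 0$, we put
\[
  \rho(\ell^r)=(r+1)^g\,\ell^{-gr/2}.
\]
We use the following bound for matrix coefficients, which requires $g\ge 2$.

\begin{Thm}[Oh \cite{oh}, Theorem 1.1]
\label{thm:oh}
Let $\pi$ be a unitary representation of $G$ without nonzero $G^1$-invariant vectors. Then for $\cK$-invariant unit vectors $v$, $v'$, we have
\[
  |\langle\pi(b^r)v,v'\rangle|\le\rho(\ell^r).
\]
\end{Thm}

This is the case of the cited theorem in which the strongly orthogonal system consists of the $g$ positive long roots. Each of them takes the value $\ell^r$ on $b^r$. The corresponding value of the Harish-Chandra function of $\mathrm{PGL}_2(\Q_\ell)$ is
\[
  \ell^{-r/2}\Bigl(1+r\,\frac{\ell-1}{\ell+1}\Bigr)\le(r+1)\ell^{-r/2}.
\]

\begin{Prop}
\label{prop:gap}
For $\varphi\in L^2(\cP_\ell)$, we have $\|P_{\ell^r}\varphi\|_2\le\rho(\ell^r)\|\varphi\|_2$.
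\end{Prop}
\begin{proof}
For small $U$, let $\cP_{\ell,U}$ be the set of subvarieties of $X_U$ whose images belong to $\cP_\ell$. For $U'\subset U$, the pullback $L^2(\cP_{\ell,U})\to L^2(\cP_{\ell,U'})$ is an isometry by \eqref{eq:push}. Let $\cH$ be the completion of the direct limit of these spaces. The set $\cP_\ell$ is a union of $\ell$-orbits and the action of $G$ preserves $d$. Hence
\[
  (\pi(\gamma)\varphi)(w)=\varphi(w\gamma)
\]
defines a unitary representation of $G$ on $\cH$. It is continuous, since the vectors with open stabilizers are dense. If $U$ is normal in $\cK$, then $\cK$ permutes transitively the subvarieties of $X_U$ with a given image in $\cA$. Thus $\cH^{\cK}=L^2(\cP_\ell)$.

Let $\cH_0$ be the closed subrepresentation generated by $\cH^{\cK}$. We show that it has no nonzero $G^1$-invariant vector. Suppose the contrary. The orthogonal projection onto the $G^1$-invariant vectors commutes with $G$, so it is not zero on $\cH^{\cK}$. We obtain a nonzero $\varphi\in L^2(\cP_\ell)$ which is invariant under $G^1\cK\ell^{\Z}$. This group consists of the elements of $G$ whose multiplier has even valuation. Take $W\in\cP_\ell$ with $\varphi(W)\ne 0$. Then $\varphi(W')=\varphi(W)$ for every $W'$ obtained from $W$ by an even number of translations of level $\ell$. By \eqref{eq:d0}, there are only finitely many such $W'$. Hence $W$ is $\ell$-periodic, which is a contradiction.

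For $\kappa\in\cK$, the group $\kappa b^r\Z_\ell^{2g}/\Z_\ell^{2g}$ corresponds to an element of $\cL_{\ell^r}$, and $\cK$ acts transitively on $\cL_{\ell^r}$. Therefore
\[
  P_{\ell^r}\varphi=\int_{\cK}\pi(\kappa b^r)\varphi\,d\kappa\qquad(\varphi\in\cH^{\cK}),
\]
where $d\kappa$ is the Haar probability measure. Thus $\langle P_{\ell^r}\varphi,\varphi'\rangle=\langle\pi(b^r)\varphi,\varphi'\rangle$ for $\varphi,\varphi'\in\cH^{\cK}$. The assertion follows from Theorem \ref{thm:oh} applied to $\cH_0$.
\end{proof}

\section{Proof of the main results}
We begin with a form of B\'ezout's inequality. The point is that its right hand side depends neither on the cover nor on the number of sections.

\begin{Lem}
\label{lem:bezout}
Let $Y$ be a cover and $f_1,\dots,f_D\in H^0(Y,\omega^k)$. For a subvariety $Z$ of $Y$, let $h(Z)$ be the proportion of the indices $i$ such that $f_i$ vanishes identically on $Z$. Let $\theta\ge 0$ and $c\ge 1$. Let $\mathcal{S}$ be a set of irreducible components of codimension $c$ of the closed set $B=\{y\in Y\mid h(y)>\theta\}$. Then
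\[
  \sum_{Z\in\mathcal{S}}(h(Z)-\theta)^c\,d(Z)\le k^c .
\]
\end{Lem}
\begin{proof}
We may assume $\theta<1$. We put $t=[\theta D]$. Let $E$ be the space spanned by the products $\prod_{i\in I}f_i$ with $\#I=D-t$. Its elements are sections of $\omega^{k(D-t)}$ on $Y^*$. Their common zeros in $Y$ are the points at which more than $t$ of the $f_i$ vanish, so they form the set $B$. Every element of $E$ vanishes along $Z\in\mathcal{S}$ to order at least
\[
  \mu_Z=Dh(Z)-t\ge D(h(Z)-\theta).
\]

For $0\le j\le c$, we construct an effective cycle $\Gamma_j$ of codimension $j$ on $Y^*$ such that each of its components contains a member of $\mathcal{S}$, and
\[
  \deg\Gamma_j\le(kD)^j\deg Y,\qquad \mult_Z\Gamma_j\ge\mu_Z^{\,j}\quad(Z\in\mathcal{S}).
\]
Let $\Gamma_0$ be the sum of the components of $Y^*$ which contain a member of $\mathcal{S}$. Suppose that $\Gamma_j$ is given and $j<c$. Each component of $\Gamma_j$ meets $Y$ and strictly contains a component of $B$. Hence a general $s\in E$ vanishes identically on none of them. We obtain $\Gamma_{j+1}$ from $\mathrm{div}(s)\cdot\Gamma_j$ by discarding the components which contain no member of $\mathcal{S}$. The bound for the degree holds because $\omega$ is ample. The bound for the multiplicity follows from the inequality $e(R/sR)\ge\mu\,e(R)$, valid for a Noetherian local domain $(R,\mathfrak{n})$, $\mu\ge 1$ and $0\ne s\in\mathfrak{n}^{\mu}$ (see \cite[Theorems 14.7 and 14.9]{matsumura}).

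For $j=c$, we obtain $\sum_Z\mu_Z^{\,c}\deg Z\le(kD)^c\deg Y$. Dividing by $D^c\deg Y$ gives the lemma.
\end{proof}

For $1\le c\le n$, we put $e_c=\max\{c,2\}$. Then $e_1+\dots+e_n=\sigma$. Theorems \ref{thm:1} and \ref{thm:3} are consequences of the following proposition.

\begin{Prop}
\label{prop:main}
Let $N_1,\dots,N_n$ be powers of primes $\ell_1,\dots,\ell_n\ne p$, which need not be distinct. Let $\Omega\subset\cA(K)$ be a nonempty set which is stable under translations of levels $\ell_1,\dots,\ell_n$, and $f\in M_k(K)$. Assume that, for each $c$, the form $f$ does not vanish identically on any $\ell_c$-periodic subvariety which meets $\Omega$. Then for all $x\in\Omega$, we have
\[
  (P_{N_n}\cdots P_{N_1}\chi_f)(x)\le k\,d_0^{-1/2}\sum_{c=1}^{n}\rho(N_c)^{2/e_c}.
\]
\end{Prop}
\begin{proof}
Let $\Omega_c$ be the set of subvarieties of $\cA$ of codimension $c$ which meet $\Omega$. By Lemma \ref{lem:basic}, it is stable under translations of levels $N_1,\dots,N_n$. We put $h_0=\chi_f$, $\theta_0=0$ and
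\[
  h_c=P_{N_c}h_{c-1},\qquad \theta_c=\theta_{c-1}+k\,d_0^{-1/2}\rho(N_c)^{2/e_c}.
\]
We prove by induction on $c$ that
\begin{equation}
\label{eq:ind}
  h_c(W)\le\theta_c\qquad\text{for all }W\in\Omega_0\cup\dots\cup\Omega_c .
\end{equation}
The case $c=n$ contains the proposition. The case $c=0$ says that $f\ne 0$, which holds because $\cA$ is $\ell_1$-periodic.

Let $c\ge 1$ and assume \eqref{eq:ind} for $c-1$. Since $P_{N_c}$ is an average, we have $h_c\le\theta_{c-1}$ on $\Omega_0\cup\dots\cup\Omega_{c-1}$. It remains to treat $\Omega_c$. We define a function $u$ on $\cP$ by
\[
  u(W)=\max\{h_{c-1}(W)-\theta_{c-1},\,0\}\quad\text{for }W\in\Omega_c,
\]
and $u(W)=0$ otherwise.

First, we show that
\begin{equation}
\label{eq:u}
  \sum_{W}u(W)^{e_c}\,d(W)\le k^{e_c}.
\end{equation}
Take a multiple $M\ge 3$ of $N_1\cdots N_{c-1}$ which is prime to $p$. On $X_M$, the chains of isogenies of levels $N_{c-1},\dots,N_1$ are given by constant chains of subgroups. Pulling back $f$ along each chain, we obtain sections $f_1,\dots,f_D$ of $\omega^k$ on $X_M$. The function $h$ of Lemma \ref{lem:bezout} for these sections is the pullback of $h_{c-1}$. Suppose $u(W)>0$. A subvariety $W'\supsetneq W$ meets $\Omega$ and has codimension less than $c$, so $h_{c-1}(W')\le\theta_{c-1}$. Hence the components of the inverse image of $W$ in $X_M$ are components of $\{h>\theta_{c-1}\}$. Lemma \ref{lem:bezout} now gives $\sum_Wu(W)^cd(W)\le k^c$. This is \eqref{eq:u} if $c\ge 2$. If $c=1$, it implies \eqref{eq:u} because $u\le 1\le k$.

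Next, we show that $u$ is supported on $\cP_{\ell_c}$. If $u(W)>0$, then $h_{c-1}(W)>0$. Hence $f$ vanishes identically on some $W'\in\Omega_c$ obtained from $W$ by successive translations. By the assumption, $W'$ is not $\ell_c$-periodic. Therefore neither is $W$.

Now let $W\in\Omega_c$, and write $e=e_c$ and $P=P_{N_c}$. Since $e\ge 2$, Jensen's inequality gives $(Pu)^{e/2}\le P(u^{e/2})$. By \eqref{eq:d0}, Proposition \ref{prop:gap} and \eqref{eq:u}, we have
\[
  d_0\,(Pu)(W)^{e}\le\|P(u^{e/2})\|_2^2\le\rho(N_c)^2\,\|u^{e/2}\|_2^2\le\rho(N_c)^2k^{e}.
\]
Thus $(Pu)(W)\le k\,d_0^{-1/2}\rho(N_c)^{2/e}$. Since $h_{c-1}\le\theta_{c-1}+u$ on $\Omega_c$, we obtain
\[
  h_c(W)\le\theta_{c-1}+(Pu)(W)\le\theta_c .
\]
This proves \eqref{eq:ind}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:3}}
We put $C=3^{n+1}n\,d_0^{-1/2}$. For Theorem \ref{thm:1}, let $\Omega$ be the set of all ordinary points. For Theorem \ref{thm:3}, let $\Omega$ be the $\ell$-adic Hecke orbit of $x$. By Lemma \ref{lem:periodic}, the assumption of Proposition \ref{prop:main} holds for any primes $\ell_c\ne p$ in the first case, and for $\ell_1=\dots=\ell_n=\ell$ in the second case.

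We put $m=[r/\sigma]$, $N_c=\ell^{e_cm}$ for $1\le c\le n$, and $N_0=\ell^{r-\sigma m}$. Then $N_0N_1\cdots N_n=\ell^r$ and
\[
  \rho(N_c)^{2/e_c}=(e_cm+1)^{2g/e_c}\ell^{-gm}\le(r+1)^g\ell^{-gm}.
\]
The estimate of Proposition \ref{prop:main} holds at every point of $\Omega$, so it is preserved by the average $P_{N_0}$. By assertion 4 of Lemma \ref{lem:basic}, we obtain \eqref{eq:main} for $N=\ell^r$ at every point of $\Omega$. This proves Theorem \ref{thm:3}. In the ordinary case, we apply the further average $P_{N/\ell^r}$ and obtain assertion 1 of Theorem \ref{thm:1}.

For assertion 2, let $\ell_1,\dots,\ell_n\ge Q$ be distinct prime divisors of $N$, and $N_c$ the exact power of $\ell_c$ dividing $N$. For $r\ge 1$, we have $(r+1)\ell^{-r/2}\le 3\ell^{-1/2}$. Since $2\le e_c\le n$, it follows that
\[
  \rho(N_c)^{2/e_c}\le 3^gQ^{-g/n}.
\]
The assertion follows from Proposition \ref{prop:main} and assertion 3 of Lemma \ref{lem:basic}. \qed

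\subsection{Proof of Theorem \ref{thm:2}}
The complex multiplication of $x$ makes its translates invariant under an element of $G$ at an auxiliary split prime. This device goes back to Linnik \cite{linnik}. We compare this invariance with the monodromy of a subvariety, in the spirit of Edixhoven-Yafaev \cite{ey}.

Let $x=(A,\lambda)$. Suppose that $z_{N_i}(f,x)\ge\varepsilon>0$ for a sequence $N_i\to\infty$ of integers prime to $p$. We derive a contradiction in five steps.

\medskip\noindent
(1) \textit{An invariant measure.}
Since $A$ is ordinary over $\overline{\F}_p$, the algebra $\End(A)\otimes\Q$ is a product of matrix algebras over CM fields. It contains a product $E$ of CM fields, of total degree $2g$, on which the Rosati involution $\dagger$ is the complex conjugation. By assertion 2 of Theorem \ref{thm:1}, there is $Q$ such that each $N_i$ has fewer than $n$ prime divisors which are at least $Q$. We choose $n$ primes greater than $Q$ and $p$ which split completely in $E$. Each $N_i$ is prime to one of them. Passing to a subsequence, we may assume that all $N_i$ are prime to the same such prime $\ell$. We use the notation of Subsection \ref{subsec:tower} for this $\ell$.

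Let $\mathfrak{l}_1,\bar{\mathfrak{l}}_1,\dots,\mathfrak{l}_g,\bar{\mathfrak{l}}_g$ be the primes of the maximal order of $E$ above $\ell$. Let $\beta$ generate a positive power of $\prod_j\mathfrak{l}_j^{5^j}$. Some positive power $\alpha$ of $\beta/\bar\beta$ is a unit of $\End(A)[1/\ell]$, and $\alpha^{\dagger}\alpha=1$. We fix a symplectic similitude $\eta:\Z_\ell^{2g}\simeq T_\ell A$ and put $a=\eta^{-1}\alpha\eta\in G^1$. Then $a$ lies in a split maximal torus $T$ of $G^1$. Its eigenvalues have valuations $\pm 5^jh$ $(1\le j\le g)$ for some integer $h>0$. Hence the values at $a$ of the roots of $T$ have pairwise distinct, nonzero valuations.

We give the set of subvarieties of $X_U$ the constructible topology, and denote by $\cX$ the projective limit over $U$. Since $K$ is countable, $\cX$ is compact and metrizable. The group $G$ acts on $\cX$ by homeomorphisms. The inverse image in $\cX$ of a constructible subset of $\cA$ is open and closed.

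For $H\in\cL_{N_i}(x)$, we transport $\eta$ to $A/H$ and obtain a point $x_H\in\cX$. Let $\mu_i$ be the average of the Dirac measures at these points. The element $\alpha$ permutes $\cL_{N_i}(x)$, and it induces an isomorphism from $x_{\alpha^{-1}H}$ to $x_Ha$. Therefore $\mu_i$ is invariant under $a$. Passing to a subsequence, we may assume that $\mu_i$ converges weakly to an $a$-invariant probability measure $\mu$.

The inverse image of the zero locus of $f$ has $\mu$-measure at least $\varepsilon$, and $\cP$ is countable. Hence there is a subvariety $W\ne\cA$ such that the fiber $\Phi$ of $\cX\to\cP$ over $W$ satisfies $\mu(\Phi)>0$. For every dense open subset $W^{\circ}$ of $W$, we then have
\begin{equation}
\label{eq:positive}
  \lim_{i\to\infty}\frac{\#\{H\in\cL_{N_i}(x)\mid x/H\in W^{\circ}\}}{D(N_i)}\ge\mu(\Phi)>0 .
\end{equation}
In particular, $W$ contains an ordinary point.

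\medskip\noindent
(2) \textit{The abelian variety at a geometric generic point of $W$ has endomorphism ring $\Z$.}
Suppose not. By spreading out an endomorphism, we find a dense open subset $W^{\circ}$ and a number $B$ such that every abelian variety in $W^{\circ}(K)$ has an endomorphism $\phi\notin\Z$ with $\tr(\phi^{\dagger}\phi)\le B$.

Let $\widetilde{x}$ be the Serre-Tate canonical lift of $x$ (see \cite{katz}), regarded over $\C$ through an embedding of the Witt vectors of $K$. The canonical lift is functorial. Hence $\cL_{N_i}(x)=\cL_{N_i}(\widetilde{x})$, the canonical lift of $x/H$ is $\widetilde{x}/H$, and all endomorphisms of $x/H$ lift to it.

Let $S$ be the set of complex principally polarized abelian varieties which have an endomorphism $\phi\notin\Z$ with $\tr(\phi^{\dagger}\phi)\le B$. Over a compact subset of the Siegel upper half space, only finitely many integral matrices can represent $\phi$, and each of them defines a proper analytic subset. Thus $S$ is closed and has measure zero. By \cite{cou}, \cite{eo}, the points $\widetilde{x}/H$ with $H\in\cL_N(\widetilde{x})$ become equidistributed for the invariant probability measure on the complex moduli space as $N\to\infty$. Hence the proportion of them which lie in $S$ tends to $0$. This contradicts \eqref{eq:positive}.

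\medskip\noindent
(3) \textit{The monodromy is irreducible.}
For $w\in\Phi$, let $\fm(w)$ be the Lie algebra of the stabilizer of $w$ in $\cK$. Fix a small $U$, and let $F$ be the function field of the image of $w$ in $X_U$. The tower is a pro-\'etale $U$-torsor over $X_U$. Hence the stabilizer of $w$ in $U$ is the image of the absolute Galois group of $F$, acting on the Tate module of the universal abelian variety $A_F$. Since $F$ contains $\overline{\F}_p$, we have $\fm(w)\subset\mathfrak{sp}_{2g}(\Q_\ell)$.

The abelian variety $A_F$ has a model over a finitely generated field $F_0$ with $F=F_0\overline{\F}_p$. Let $\fa$ be the Lie algebra of the image of the absolute Galois group of $F_0$. We use the theorem of Zarhin and Mori (see \cite{zarhin}): over a finitely generated field of characteristic $p$, the rational $\ell$-adic Tate module of an abelian variety is semisimple, and its Galois endomorphisms are spanned by the endomorphisms of the abelian variety. Applying this to the finite extensions of $F_0$ and using (2), we see that $\fa$ acts absolutely irreducibly. Hence $\fa$ is the sum of $[\fa,\fa]$ and a space of scalars. Since $\mathrm{Gal}(F/F_0)$ is abelian, we have $[\fa,\fa]\subset\fm(w)$. Therefore $\fm(w)$ acts irreducibly on $\Q_\ell^{2g}$.

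\medskip\noindent
(4) \textit{The monodromy is open in $G^1$.}
Since $\cK$ is open in $G$, we have
\[
  \fm(w\gamma)=\Ad(\gamma)^{-1}\fm(w)\qquad(\gamma\in G,\ w,\,w\gamma\in\Phi).
\]
The compact group $\cK$ acts continuously and transitively on $\Phi$. Hence $w\mapsto\fm(w)$ is a continuous map from $\Phi$ to a Grassmannian. We apply the Poincar\'e recurrence theorem to the intersections of $\Phi$ with the members of a countable base of $\cX$. Since $\mu(\Phi)>0$, we obtain $w\in\Phi$ and integers $i_1<i_2<\cdots$ such that $wa^{i_j}\in\Phi$ and $wa^{i_j}\to w$. Putting $\fm=\fm(w)$, we have
\[
  \Ad(a)^{-i_j}\fm\longrightarrow\fm .
\]

The eigenspaces of $\Ad(a)$ are $\mathrm{Lie}(T)$ and the root spaces, and the eigenvalues have distinct absolute values. We filter $\mathfrak{sp}_{2g}(\Q_\ell)$ by the rate of growth under $\Ad(a)^{-1}$ and choose a basis of $\fm$ adapted to this filtration. This shows that $\Ad(a)^{-i}\fm$ converges to the associated graded subspace of $\fm$. Hence $\fm$ is the sum of a subspace of $\mathrm{Lie}(T)$ and of the root spaces for some set $R$ of roots.

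The weights of $T$ on $\Q_\ell^{2g}$ have multiplicity one, and the roots are exactly the differences of two distinct weights. For two weights, we write $\xi\to\xi'$ if $\xi'-\xi\in R$. If $\xi\to\xi'\to\xi''$ and $\xi\ne\xi''$, then $\xi\to\xi''$, because $\fm$ is a Lie algebra. Thus for each weight $\xi$, the weight spaces of $\xi$ and of all $\xi'$ with $\xi\to\xi'$ span an $\fm$-submodule. By (3), it is the whole space. Therefore $R$ contains all roots, and $\fm=\mathfrak{sp}_{2g}(\Q_\ell)$. So the stabilizer $J$ of $w$ in $G^1$ is open.

\medskip\noindent
(5) \textit{Conclusion.}
The Weil pairing attaches to a point of $\cX$ an isomorphism $\Z_\ell\simeq\Z_\ell(1)$. The group $G^1$ preserves it, and $\cK$ changes it by the multiplier. Hence the points $wa^{i_j}\in\Phi=w\cK$ lie in $w\,\Sp_{2g}(\Z_\ell)$. This set is finite by (4). Therefore $a^i\in J$ for some $i>0$.

Conjugation by $a^{i}$ or by $a^{-i}$ contracts any given root subgroup of $G^1$ to the identity. Since $J$ is open, it contains all root subgroups, and so $J=G^1$. We have
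\[
  G=G^1\ell^{\Z}\cK\ \cup\ G^1\ell^{\Z}b\,\cK .
\]
Hence the $\ell$-orbit of $W$, which is the image of $wG$ in $\cP$, has at most two elements. Thus $W$ is $\ell$-periodic and contains an ordinary point. By Lemma \ref{lem:periodic}, we have $W=\cA$, contrary to the choice of $W$. \qed

\subsection{Proof of Corollary \ref{cor:1}}
Let $f\in M_k(\C_p)$ be nonzero. After scaling, we may assume $\|f\|=1$. By the $q$-expansion principle \cite[Chapter V]{fc}, $f$ belongs to $M_k(\cO)$ and its reduction $\bar f\in M_k(\overline{\F}_p)$ is nonzero. Let $\bar x$ be the reduction of $x$. Since $p\nmid N$, reduction identifies $\cL_N(x)$ with $\cL_N(\bar x)$. We have $|f(x/H)|\le 1$, with equality if and only if $\bar f(\bar x/H)\ne 0$. Hence the proportion of $H$ with $|f(x/H)|<\|f\|$ is $z_N(\bar f,\bar x)$. Assertion 1 follows from Theorem \ref{thm:1}.

The Berkovich space is compact, and $|f|$ extends to a continuous function on it by the metric of the integral model. Let $\mu$ be a cluster point of our measures. By Theorem \ref{thm:2}, the support of $\mu$ is contained in the closed set $\{|f|=\|f\|\}$ for every form $f$ of every weight. A point of the Berkovich space is determined by the absolute values of the quotients of forms of the same weight. Hence the support of $\mu$ is the Gauss point. This proves assertion 2. \qed

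\subsection{Proof of the lower bound}
We prove Theorem \ref{thm:4}. The moduli stack is flat over $\Z$, so $M_k(\Z)\otimes K$ injects into $M_k(K)$. Since $\omega$ is ample on the minimal compactification over $\C$, there are an integer $k_0\ge 1$ and a constant $c_0>0$, depending only on $g$, such that
\[
  \dim_K M_k(K)\ge\dim_{\C}M_k(\C)\ge c_0k^n
\]
for all multiples $k$ of $k_0$. The vanishing at all points $x/H$ with $H\in\cL_N(x)$ imposes at most $D(N)\le 3N^n$ linear conditions. Let $k$ be the least multiple of $k_0$ with $c_0k^n>3N^n$. Then a nonzero form of weight $k$ satisfies all the conditions, and $k\le\bigl((3/c_0)^{1/n}+k_0\bigr)N$. \qed

\end{document}
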